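\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{definition}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\renewcommand{\d}{\partial}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\br}[1]{\left\langle #1 \right\rangle}
\newcommand{\Step}[1]{\medskip\noindent \underline{Step #1:}}

\begin{document}
\title[Failure of Asymptotic Completeness]{Failure of Asymptotic Completeness for the Defocusing Wave Equation with
Finite-Energy Data}
\author{Claude}
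\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $\d_t^2u-\Delta u+|u|^{p-1}u=0$ in $n\geq 2$ space dimensions. For every short-range power below
the conformal one, that is, for $1+\frac{2}{n-1}<p<1+\frac{4}{n-1}$, we construct real finite-energy solutions that do not
approach any free wave. Part of their energy concentrates on a set of directions of measure zero. The data that fail to
scatter are dense in the energy space.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the long-time behavior of real solutions to the defocusing equation
\begin{equation}\label{we}
\left\{
\begin{array}{rl}
\d_t^2 u - \Delta u + |u|^{p-1}u &= 0 \quad\quad \text{in\: $\R^n \times (0,\infty)$} \\
(u,\d_tu)|_{t=0} &= (u_0,u_1)
\end{array}\right.
\end{equation}
with $n\geq2$. The data lie in the energy space $\mathcal X$, which consists of the pairs with $u_0\in L^{p+1}$ and
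$\nabla u_0,u_1\in L^2$. When $(n-2)p<n+2$, each such pair gives rise to a unique global weak solution that is bounded in
$\mathcal X$. This solution conserves energy and obeys finite speed of propagation; see Ginibre and Velo \cite{GV1}. We say
that it \textit{scatters} if there is a finite-energy solution $u_L$ of the homogeneous wave equation such that
\begin{equation*}
\|\nabla_{t,x}(u-u_L)(t)\|_{L^2(\R^n)}\to0\quad\text{as\, $t\to\infty$.}
\end{equation*}

Localized free waves decay like $t^{-(n-1)/2}$ along the light cone. Weighted estimates that make this precise, such as
those of Karageorgis \cite{Ka}, are the starting point for treating the nonlinearity as a perturbation. At this rate, the
coefficient $|u|^{p-1}$ is integrable in time exactly when $p>1+2/(n-1)$, and such powers are called \textit{short-range}.
Moreover, the defocusing sign rules out solitary waves. The problem of asymptotic completeness in the energy space asks
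whether every finite-energy solution then scatters.

The answer is affirmative for the energy-critical power \cite{BG, Na}. For smaller powers, scattering has been proved under
additional assumptions on the data, beginning with Strauss \cite{St} and continuing with Pecher \cite{Pe}, Ginibre and Velo
\cite{GV2} and Hidano \cite{Hi}. Yang \cite{Ya} showed that data with a finite weighted energy of suitable order scatter when
$n\geq3$ and $p>(1+\sqrt{n^2+4n-4})/(n-1)$, a threshold which lies below the conformal power $1+4/(n-1)$. For data that
merely have finite energy, the known results concern \textit{exterior scattering}, namely convergence to a free wave in each
region $|x|>t-R$. Shen \cite{Sh} proved this for $3\leq n\leq5$ and $1+6/n<p<1+4/(n-2)$, while Li, Shen and Wei \cite{LSW}
proved it for radial solutions when $n=2$ and $p>1+2\sqrt3$.

We show that asymptotic completeness is false for all short-range powers below the conformal one. Given a compact set
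$\mathcal K\subset S^{n-1}$, let
\begin{equation*}
\Gamma(t)=\bigl\{x\in\R^n \::\: t-1\leq|x|\leq t,\quad \operatorname{dist}(x/|x|,\mathcal K)\leq t^{-1/2}\bigr\}.
\end{equation*}

\begin{theorem}\label{main}
Let $n\geq2$ and suppose that
\begin{equation}\label{range}
1+\frac2{n-1}<p<1+\frac4{n-1}\:.
\end{equation}
Then there exist a compact set $\mathcal K\subset S^{n-1}$ of measure zero and a real finite-energy solution $u$ of
\eqref{we} with the following properties.
\begin{itemize}
\item[(a)] The energy of $u$ concentrates on the directions in $\mathcal K$, in the sense that
\begin{equation*}
\limsup_{t\to\infty}\int_{\Gamma(t)}|\nabla_{t,x}u|^2\,dx>0.
\end{equation*}
\item[(b)] For every finite-energy free wave $u_L$, one has
\begin{equation*}
\limsup_{t\to\infty}\int_{\Gamma(t)}|\nabla_{t,x}(u-u_L)|^2\,dx>0.
\end{equation*}
\end{itemize}
\end{theorem}

Thus, even exterior scattering fails. In Corollary \ref{dense}, we deduce that non-scattering data occur at every positive
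energy and form a dense subset of $\mathcal X$. To our knowledge, these are the first examples of non-scattering solutions to
\eqref{we} with a short-range, energy-subcritical power.

When $n=3$, the range \eqref{range} is $2<p<3$. Its upper endpoint cannot be raised, since exterior scattering holds for
$3<p<5$ by \cite{Sh}. Below the conformal power, the theorem also shows that one can remove neither the weight from \cite{Ya}
nor the radial symmetry from \cite{LSW}. We do not claim that our data are smooth, that they decay at a prescribed rate, or
that $u_0\in L^2$. Nor do we settle asymptotic completeness for $p\geq1+4/(n-1)$.

Let us outline the construction. Near the light cone, the solution is the sum of a \textit{background} and a \textit{signal}.
The background oscillates rapidly along the outgoing rays. After averaging, it acts on the signal as a positive potential plus
a quadratic term, and we are free to prescribe both. The quadratic term is used to raise the frequency $k$ of the signal again
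and again without loss of energy. The potential squeezes the signal towards a Cantor set of directions, which offsets the decay
that would otherwise end the interaction. Since the same piece of background acts on all the oscillations of the signal, each
step costs only a negative power of $k$ in energy, and the total cost is finite.

Several ingredients are borrowed. Averaging over a rapid phase is standard in nonlinear geometric optics \cite{JMR}, frequency
conversion by a modulated quadratic term goes back to \cite{ABDP}, and the transport of a ground state is an instance of the
adiabatic theorem \cite{Kt}. Chains of energy transfers to higher frequencies were designed for other equations in
\cite{CKSTT, Ta}. We solve backwards in time and pass to a limit as in \cite{Me}, and our modified energy is a normal form in
the spirit of \cite{Sa}.

Throughout the paper, we write
\begin{equation*}
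d=n-1,\qquad \gamma=\frac{d(p-1)}2\:,\qquad f(u)=|u|^{p-1}u,\qquad \Box=\d_t^2-\Delta.
\end{equation*}
Then \eqref{range} says that $1<\gamma<2$. We shall work in the following conformal coordinates.

\begin{lemma}[Inversion]\label{inv}
Write $x=(x_1,x')$. In the half-space $t+x_1>0$, set
\begin{equation*}
\tau=-\frac2{t+x_1}\:,\qquad s=\frac{t^2-|x|^2}{t+x_1}\:,\qquad y=\frac{2x'}{t+x_1}\:,\qquad u=|\tau|^{d/2}G(\tau,s,y).
\end{equation*}
\begin{itemize}
\item[(a)] One has $\Box u+f(u)=|\tau|^{d/2+2}\,\mathcal P(G)$, where
\begin{equation*}
\mathcal P(G)=2\d_s\d_\tau G-\Delta_yG+|\tau|^{\gamma-2}f(G).
\end{equation*}
\item[(b)] Translations in $y$ are isometries. Along a future-directed causal curve, $s$ and $\tau$ are non-decreasing and
$|y-y'|^2\leq2(s-s')(\tau-\tau')$ for any two points.
\item[(c)] For bounded $y$, the energy fluxes of $u$ through level sets of $s$ and of $\tau$ are bounded, respectively, by
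constant multiples of
\begin{gather}
\iint\bigl(\tau^2|\d_\tau G|^2+G^2+|\nabla_yG|^2+|\tau|^{\gamma-2}|G|^{p+1}\bigr)\,dy\,d\tau,\label{fl1}\\
\iint\bigl(|\d_sG|^2+\tau^2|\nabla_yG|^2+|\tau|^{\gamma}|G|^{p+1}\bigr)\,dy\,ds.\label{fl2}
\end{gather}
\end{itemize}
\end{lemma}

\begin{proof}
With $v=-1/\tau$, the inverse transformation is
\begin{equation}\label{tx}
t=v\Bigl(1+\frac{|y|^2}4\Bigr)+\frac s2\:,\qquad x_1=v\Bigl(1-\frac{|y|^2}4\Bigr)-\frac s2\:,\qquad x'=vy.
\end{equation}
The Minkowski metric becomes $2\,ds\,dv-v^2|dy|^2=v^2(2\,ds\,d\tau-|dy|^2)$, which gives (b). It also gives
$\Box=2\d_s\d_v+(d/v)\d_s-v^{-2}\Delta_y$, whence (a). Finally, the volume form is $v^d\,ds\,dv\,dy$, and $\d_t$ has bounded
components in the null frame $\d_s,\d_v,v^{-1}\nabla_y$. The flux density through either null hypersurface is thus controlled
by $|u|^{p+1}$ and the squares of the tangential frame derivatives. This is (c).
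\end{proof}

Section \ref{bb} collects the building blocks, and section \ref{ap} assembles them into an approximate solution. In section
\ref{er}, we show that this solution is stable backwards in time. Theorem \ref{main} and Corollary \ref{dense} are proved in
section \ref{ns}.

\section{Scales and Building Blocks}\label{bb}

We begin with the profile of the background.

\begin{lemma}\label{prof}
There is a Lipschitz function $h(\vartheta,\al)$, defined for $\vartheta\in\R$ and small $|\al|$, which has period $1$ and mean
zero in $\vartheta$, and for which
\begin{equation*}
g(x,\al)\equiv\int_0^1f(h(\vartheta,\al)+x)\,d\vartheta
\end{equation*}
is affine in $\al$, smooth for $|x|<1/2$, and of the form $g(x,\al)=x+\al x^2+O(x^3)$.
\end{lemma}

\begin{proof}
Since \eqref{range} excludes $p=3$, the functions $r$, $r^p$, $r^{p-2}$ are linearly independent on $(1/2,1)$. Hence there is
an odd smooth function $\varphi$, supported in $1/2<|r|<1$, with $\int r\varphi=\int f\varphi=0$ and $\int f''\varphi=2$.
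Define $h$ for $0\leq\vartheta\leq1/2$ by $\int_{-1}^h(\frac12+\al\varphi)\,dr=2\vartheta$ and extend it evenly and
periodically. Its values are then distributed on $[-1,1]$ with density $\frac12+\al\varphi$, so its mean is zero and
\begin{equation*}
g(x,\al)=\frac{(1+x)^{p+1}-(1-x)^{p+1}}{2(p+1)}+\al\int f(r+x)\varphi(r)\,dr.
\end{equation*}
The first term is $x+O(x^3)$ and the integral is $x^2+O(x^3)$.
\end{proof}

The construction depends on three large integers $N$, $K$, $J$, to be chosen in this order. We call a constant
\textit{absolute} if it depends only on $n$ and $p$. Let $\la=1+\sqrt2$. We parametrize time by a large variable $\si$ and set
\begin{equation}\label{sc}
\begin{gathered}
k=\la^{\si/(2N)},\qquad \e=k^{-1/8},\qquad \ell=\rho^{\si},\qquad m=\ell^{-1}\e^{-1/2},\\
A_0=\e^{-2}k^{-1}(2\rho)^{-d\si/2},\qquad \tau=-k\e^{-3}m^{-2}=-\ell^2\e^{-10}.
\end{gathered}
\end{equation}
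Here $k$ will be the frequency of the signal, $\ell$ its transverse scale, and $A_0$ the amplitude of the background. The
constant $\rho$ is determined by the requirement that
\begin{equation}\label{bal}
m^2=|\tau|^{\gamma-2}A_0^{p-1}.
\end{equation}
Both sides are exponentials in $\si$, and \eqref{bal} reads $(2-\gamma)\ln\rho=-\gamma\ln2+O(1/N)$. Since $1<\gamma<2$, it
follows that $\rho$ stays in a fixed compact subset of $(0,1/2)$ for large $N$. Also, $d\tau/d\si=\mu|\tau|$ for a constant
$\mu$ that lies between two positive absolute constants. We write $O^*(\e^l)$ for a quantity bounded by $C\si^C\e^l$, where $C$
may depend on $N$ and $K$.

\medskip
Next, we introduce the potential wells that carry the signal. Fix an absolute integer $i_0$ and an absolute $c>0$ such that
$\sum_{l>i}l^2\rho^l\leq(1-c)i^2\rho^i$ for $i\geq i_0$ and $\sqrt d\sum_{i\geq i_0}i^2\rho^i\leq1$. With each $e_i$ ranging over
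$\{\pm1\}^d$, let
\begin{equation*}
\mathcal C_j=\Bigl\{\sum_{i_0\leq i<j}i^2\rho^ie_i\Bigr\},\qquad \mathcal K_0=\Bigl\{\sum_{i\geq i_0}i^2\rho^ie_i\Bigr\}.
\end{equation*}
Two such sums that first differ at the index $i$ are at least $ci^2\rho^i$ apart. The set $\mathcal K_0$ is a compact subset of
the closed unit ball of $\R^d$, and it has measure zero because $\rho<1/2$.

During the interval $j\leq\si\leq j+1$, the well at each $y_0\in\mathcal C_j$ splits into $2^d$ wells. To describe this, fix a
smooth non-decreasing $\eta$ which is $0$ on $(-\infty,1/2]$ and $1$ on $[3/4,\infty)$. Fix also a smooth, even, convex $\beta$
with $\beta''(0)>0$ and $\beta(r)=|r|$ for $|r|\geq1$. For $\si$ near $[j,j+1]$, put
\begin{gather*}
Y=\frac{y-y_0}\ell\:,\qquad L=\eta(\si-j)\,j^2\rho^{j-\si},\qquad D=\min_{e\in\{\pm1\}^d}|Y-Le|,\\
P=\sum_{i=1}^d\Bigl(Y_i^2+L^2-2\beta(LY_i)+2\bigl(1-\eta(\si-j)\bigr)\beta(0)\Bigr).
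\end{gather*}
Then $P=D^2+O(1)$. The function $\psi=e^{-P/2}$ is annihilated by $H=-\Delta_Y+Q$, where
\begin{equation*}
Q=\sum_{i=1}^d\Bigl(\bigl(Y_i-L\beta'(LY_i)\bigr)^2-1+L^2\beta''(LY_i)\Bigr).
\end{equation*}
Since $(\beta')^2+\beta''$ has a positive lower bound, we have $Q\geq cD^2-C$ uniformly in $L$.

For large $j$, the sets $\{P\leq5\si^2\}$ attached to distinct points $y_0$ are disjoint. On these sets, the formulas with
indices $j-1$ and $j$ agree near $\si=j$, as both give $P=|y-y_0|^2/\ell^2$ with $y_0\in\mathcal C_j$. Thus $P$, $Q$, $\psi$
are well defined there as functions of $(\si,y)$. For $r\leq4$, let $\Omega_r=\{P\leq r\si^2\}$. For $r\leq3$, let
$\chi_r=\chi(P/\si^2-r)$, where $\chi$ is a smooth cutoff equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

\begin{definition}
A smooth function $\varphi(\si,y)$ with support in $\Omega_2$ belongs to $\cS^l$ if the following holds. For each large $j$,
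and for $\si$ in a neighborhood of $[j,j+1]$ whose size does not depend on $j$, one has
\begin{equation*}
\varphi(\si,y)=\sum_{y_0\in\mathcal C_j}\varphi_j\bigl(\si,(y-y_0)/\ell\bigr),
\end{equation*}
where $\varphi_j$ is even in each $Y_i$ and supported in $P\leq2\si^2$, and every $(\si,Y)$-derivative of $\varphi_j$ is
$e^{-MD}O^*(\e^l)$ for every $M$. We set $\cS^\infty=\bigcap_l\cS^l$.
\end{definition}

Note that $\cS^l\cdot\cS^{l'}\subset\cS^{l+l'}$ and that $\cS^l$ is preserved by $H$ and by the operator
\begin{equation*}
\mathcal D=(2\rho)^{d\si/2}\,\d_\si\,(2\rho)^{-d\si/2},
\end{equation*}
where $y$ is held fixed. Let $\br{\varphi,\varphi'}=(2\rho)^{-d\si}\int\varphi\varphi'\,dy$, and let $\Psi$ be the positive
multiple of $\chi_1\psi$ for which $\br{\Psi,\Psi}=1$. Then $\Psi$ is bounded by an absolute constant and
\begin{equation}\label{Psi}
\Psi\in\cS^0,\qquad H\Psi\in\cS^\infty,\qquad\br{\mathcal D\Psi,\Psi}=0.
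\end{equation}

\begin{lemma}\label{ell}
If $\varphi\in\cS^l$ and $\br{\varphi,\Psi}=0$, then there is $\varphi'\in\cS^l$ with $H\varphi'-\varphi\in\cS^\infty$.
Moreover, $\varphi'$ vanishes at each time $\si$ at which $\varphi$ does.
\end{lemma}

\begin{proof}
Fix $j$ and consider $H$ on the functions of $Y\in\R^d$ that are even in each variable. Its quadratic form is
$\int|\nabla(b/\psi)|^2\psi^2\,dY$. On the positive orthant, $\psi^2$ is comparable to a translate of $e^{-|Y|^2}$. The
restriction of such a Gaussian to any convex set satisfies the Poincar\'e inequality with a universal constant \cite{BL}. Hence
$H\geq c$ on the orthogonal complement of $\psi$, uniformly in $L$.

The component of $\varphi_j$ along $\psi$ decays faster than any power of $\e$, together with its derivatives. We remove it and
apply $H^{-1}$ to obtain a function $b_j\perp\psi$ with $\|b_j\|_2=O^*(\e^l)$. Pairing $Hb$ with $e^{2MD}b$ and using
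$Q\geq cD^2-C$, we find that
\begin{equation*}
\|e^{MD}b\|_2\leq C_M\bigl(\|e^{MD}Hb\|_2+\|b\|_2\bigr).
\end{equation*}
All derivatives of $Q$ are polynomially bounded in $\si$ and $D$. Elliptic regularity therefore gives the required bounds for
the $Y$-derivatives of $b_j$. Those for the $\si$-derivatives follow by induction, upon differentiating the equation and the
relation $b_j\perp\psi$. Replacing $b_j$ by $\chi_1b_j$ creates an error that decays faster than any power of $\e$.

It remains to glue. Near $\si=j$, the sum of the translates of $\chi_1b_j$ over $\mathcal C_j$ also has the symmetry required
for the index $j-1$. We may thus use a partition of unity in $\si$ that passes from $\chi_1b_{j-1}$ to $\chi_1b_j$ slightly
before $\si=j$.
\end{proof}

We now turn to the frequencies. The $r$th \textit{conversion} takes place in the time interval
$\mathcal I_r=[rN+\frac18,rN+\frac38]$ and involves the wave numbers
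\begin{equation}\label{tri}
(\ka_1,\ka_2,\ka_3)=\left\{
\begin{array}{ll}
\la^q\,(\sqrt2-1,\:1,\:\sqrt2)&\text{if\, $r=2q$}\\[1mm]
\la^q\,(\sqrt2,\:1,\:\sqrt2+1)&\text{if\, $r=2q+1$.}
\end{array}\right.
\end{equation}
In either case $\ka_3=\ka_1+\ka_2$, and the set $\{\ka_2,\ka_3\}$ of one conversion is the set $\{\ka_1,\ka_2\}$ of the next. A
wave number is \textit{active} from the beginning of the conversion in which it appears as $\ka_3$ until the end of the one in
which it appears as $\ka_1$. Thus three wave numbers are active during a conversion and two are active otherwise. All of them
are comparable to $k$. The reason for the choice \eqref{tri} is that it produces no unwanted resonances of any order.

\begin{lemma}\label{res}
For $\nu\in\Z^3$, let $\ka_\nu=\sum\nu_i\ka_i$ and $\ka_\nu'=\sum\nu_i/\ka_i$. Then $\ka_\nu\ka_\nu'=1$ if and only if
$|\nu|=1$.
\end{lemma}

\begin{proof}
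Up to order and scale, the triple is $(\sqrt2\pm1,1,\sqrt2)$. Writing $\nu=(a,\pm b,c)$, we get
\begin{equation*}
\ka_\nu=\pm(b+a)+(a+c)\sqrt2,\qquad2\ka'_\nu=\pm2(b-a)+(2a+c)\sqrt2.
\end{equation*}
Suppose $\ka_\nu\ka_\nu'=1$ and let $M=(b+a)^2-2(a+c)^2$ be the norm of $\ka_\nu$ in $\Z[\sqrt2]$. The norm of $2\ka'_\nu$ is
even and equal to $4/M$, so $M$ divides $2$. Since $M\ka'_\nu$ is the conjugate of $\ka_\nu$,
\begin{equation*}
M(b-a)=b+a,\qquad M(2a+c)=-2(a+c).
\end{equation*}
If $M=1$, then $a=c=0$. If $M=-1$, then $b=c=0$. If $M=-2$, then $a=b=0$. In each case, the value of $M$ forces $|\nu|=1$. If
$M=2$, then $b=3a$ and $c=-3a/2$, so $M=31a^2/2$, which is impossible. The converse is clear.
\end{proof}

Each wave number will have a complex amplitude $b_i(\si)$, which must vanish when that wave number is not active. The
amplitudes will be constant between conversions, while on $\mathcal I_r$ they will satisfy
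\begin{equation}\label{ode}
\dot b_1=-c_1\bar\xi\,\bar b_2b_3,\qquad\dot b_2=-\bar\xi\,\bar b_1b_3,\qquad\dot b_3=c_3\,\xi\,b_1b_2.
\end{equation}
Here $c_i=\ka_i/\ka_2$, and $\xi(\si)$ is a control supported in the interior of the intervals $\mathcal I_r$.

\begin{lemma}\label{tw}
\begin{itemize}
\item[(a)] There is a smooth real solution $(b,\xi)$ with these support properties for which $\sum b_i^2$ is a positive
constant. Up to a translation in $\si$, its restriction to $\mathcal I_r$ depends only on the parity of $r$, and not on $N$.
\item[(b)] Consider the linearization of the system at this solution, and add to each equation a smooth source which vanishes
when the corresponding wave number is not active. If the sources and all their derivatives are $O^*(\e^l)$, then there is a
solution $(\tilde b,\tilde\xi)$ with the above support properties which satisfies the same bounds.
\end{itemize}
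\end{lemma}

\begin{proof}
Set $I_i=|b_i|^2/\ka_i$. Then $I_1+I_3$ and $I_2+I_3$ are conserved. Suppose that $\xi\geq0$ and that initially $b_1,b_2>0$,
$b_3=0$ and $I_1<I_2$. Then $b_2$ stays bounded away from zero, while $(b_1/\sqrt{c_1},b_3/\sqrt{c_3})$ rotates with angular
velocity $\sqrt{c_1c_3}\,\xi b_2$. We choose a bump function $\xi$ for which the total angle is $\pi/2$. The conversion then maps
$(I_1,I_2,0)$ to $(0,I_2-I_1,I_1)$. Start the conversion $2q$ with $(I_1,I_2)=\la^{-q}(1,\la)$. Since $\la>2$, two conversions
can be performed, and they lead to $\la^{-q}(\la-2,1)=\la^{-q-1}(1,\la)$. This proves (a).

For (b), we solve backwards on $\mathcal I_r$, starting with $\tilde b_1=0$ at the right endpoint. We must choose $\tilde\xi$ so
that $\tilde b_3=0$ at the left endpoint. It suffices to find two controls whose responses, for zero sources and zero terminal
data, are linearly independent over $\R$. The control $\tilde\xi=\xi$ amounts to a change of time and gives the real value
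$\tilde b_3=-c_3b_1b_2\int\xi\neq0$ at the left endpoint. For the second control, note that \eqref{ode} implies
\begin{equation*}
\frac d{d\si}\,(b_1b_2\bar b_3)=\bar\xi\,\mathcal M,\qquad\mathcal M=c_3|b_1b_2|^2-c_1|b_2b_3|^2-|b_1b_3|^2.
\end{equation*}
Take $\tilde\xi=i\xi\mathcal M$ and linearize the imaginary part of this identity. At the left endpoint, we get
$-b_1b_2\operatorname{Im}\tilde b_3=\int\xi\mathcal M^2$. This is positive, as $b_1b_2b_3$ is not constant.

With $\tilde\xi$ chosen in this way, the values $X_q\in\R^4$ of the two active amplitudes at $\si=2qN$ satisfy
$X_q=\mathcal LX_{q+1}+O^*(\e^l)$ for a fixed matrix $\mathcal L$ and a given inhomogeneous term. Dividing by
$\e^l=\la^{-ql/8}$, we obtain a recursion $X'_q=\mathcal L'X'_{q+1}+O(q^C)$. On the spectral subspace of $\mathcal L'$ for the
open unit disc, we sum from $q=\infty$. On the complementary one, $\mathcal L'$ has an inverse whose powers grow at most
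polynomially, and we solve forwards. This gives a solution with $X'_q=O(q^C)$, and (b) follows.
\end{proof}

\section{The Approximate Solution}\label{ap}

To each wave number $\ka_i$ we attach the phase
\begin{equation*}
\theta_i=\ka_is+\frac{\Theta(\tau)}{2\ka_i}\:,\qquad\text{where}\quad\Theta'(\tau)=m^2.
\end{equation*}
A \textit{wave sum of order $l$} is a real function $\sum_\nu W_\nu(\si,y)e^{i\nu\cdot\theta}$ in which $|\nu|$ is bounded, the
coefficients lie in $\cS^l$ with uniform bounds, and $W_\nu$ vanishes unless all wave numbers with $\nu_i\neq0$ are active. The
signal and the amplitude of the background will be
\begin{equation*}
w=\e^2A_0W,\qquad A=A_0\,a\,\chi_3,\qquad\text{where}\quad a=(1+\e Q)^{1/(p-1)}
\end{equation*}
and $W$ is a wave sum of order $0$. The parameter $\al$ of Lemma \ref{prof} will vanish between conversions. On
$\mathcal I_r$, it will be given in terms of a control $\xi$ by
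\begin{equation}\label{pump}
\al=\frac{2\e\,\ka_1\ka_3}{\mu k^2\br{\Psi^2,\Psi}}\:\operatorname{Im}\bigl(\xi e^{i(\theta_3-\theta_1-\theta_2)}\bigr).
\end{equation}
Since $\ka_3=\ka_1+\ka_2$, this is a function of $\tau$ alone. With $b_i$ as in Lemma \ref{tw}, let
\begin{equation}\label{W0}
W^0=2\operatorname{Re}\sum_i\frac k{\ka_i}\,b_i\,\Psi e^{i\theta_i}.
\end{equation}
We first solve the averaged equation to high order.

\begin{prop}\label{wkb}
Given $K$, one can add a wave sum of order $1$ to $W^0$, and a term that is $O^*(\e)$ with all derivatives to the control of
Lemma \ref{tw}(a), in such a way that
\begin{equation*}
R\equiv\frac{1}{m^2\e^2A_0}\Bigl(2\d_s\d_\tau w-\Delta_yw+|\tau|^{\gamma-2}A^p\,g(w/A,\al)\Bigr)=O^*(\e^K).
\end{equation*}
Outside $\Omega_2$, where $w=0$, the last term is understood to be zero.
\end{prop}

\begin{proof}
We may replace $g$ by its Taylor polynomial of degree $K$ in $x$, so that $R$ becomes a wave sum. By \eqref{sc}, we have
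$\d_\tau=\mu^{-1}\e^3m^2k^{-1}\d_\si$ and $m^{-2}\Delta_y=\e\Delta_Y$. Together with \eqref{bal}, this gives
\begin{align}\label{R}
R&=\sum_\nu\Bigl[(1-\ka_\nu\ka'_\nu)W_\nu+\e HW_\nu+\frac{2i\e^3\ka_\nu}\mu\,\mathcal D\Bigl(\frac{W_\nu}k\Bigr)\Bigr]
e^{i\nu\cdot\theta}\notag\\
&\quad+\e^{-2}a^p\bigl[g(\e^2W/a,\al)-\e^2W/a\bigr].
\end{align}
The second line equals $\e^3(\al/\e)W^2$ plus $\e^4$ times a polynomial in $W$ and $\al/\e$, whose coefficients are $O^*(1)$
with all derivatives. We call $\nu$ resonant if $|\nu|=1$, and we refer to the functions $\br{R_\nu,\Psi}$ with $\nu$ resonant
as the \textit{parallel components} of $R$.

Suppose for the moment that $W$ is of the form \eqref{W0}, with arbitrary amplitudes and control. Then $R$ has order $3$. By
\eqref{Psi} and \eqref{pump}, its parallel components at $e^{i\theta_1}$, $e^{i\theta_2}$, $e^{i\theta_3}$ are equal, up to
$O^*(\e^4)$, to $2i\e^3/\mu$ times
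\begin{equation}\label{par}
\dot b_1+c_1\bar\xi\,\bar b_2b_3,\qquad\dot b_2+\bar\xi\,\bar b_1b_3,\qquad\dot b_3-c_3\,\xi\,b_1b_2.
\end{equation}
For the solution of Lemma \ref{tw}(a), they are therefore $O^*(\e^4)$.

Assume now that $W-W^0$ has order $1$, that the control has been changed by $O^*(\e)$, and that $R$ has order $l\geq3$. We raise
the order of $R$ by three successive corrections.

\Step{1} We make the parallel components $O^*(\e^{l+1})$. For $l=3$, this is already the case. For $l\geq4$, we change the
amplitudes in \eqref{W0} and the control by quantities $\tilde b,\tilde\xi$ of size $O^*(\e^{l-3})$. In view of \eqref{Psi} and
\eqref{R}, this changes $R$ by a wave sum of order $l$. Its parallel components are $2i\e^3/\mu$ times the linearization of
\eqref{par}, with an error $O^*(\e^{l+1}+\e^{2l-3})=O^*(\e^{l+1})$. Lemma \ref{tw}(b) thus allows us to cancel those of $R$.

\Step{2} For each resonant $\nu$, we apply Lemma \ref{ell} to the part of $R_\nu$ orthogonal to $\Psi$, and we subtract
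$\e^{-1}$ times the resulting function from $W_\nu$. The term $\e HW_\nu$ cancels that part modulo $\cS^\infty$. Since the
correction has order $l-1$, all its other contributions to \eqref{R} have order $l+2$.

\Step{3} For each non-resonant $\nu$, we subtract $R_\nu/(1-\ka_\nu\ka'_\nu)$ from $W_\nu$. By Lemma \ref{res}, the denominators
range over a finite set of nonzero numbers. This cancels $R_\nu$ and creates only terms of order $l+1$.

\medskip
These corrections preserve reality and the support conditions, and after them $R$ has order $l+1$. Finitely many repetitions
complete the proof.
\end{proof}

We now restore the rapid oscillation. From here on, a subscript $j$ on a quantity from \eqref{sc} denotes its value at
$\si=j$. Let $\vartheta(\tau)$ be continuous and piecewise linear, with slope $2^{j/2}m_j^2/k_j$ for $j\leq\si\leq j+1$. Our
approximate solution is
\begin{equation*}
G_a=U+w,\qquad U=A\,h(\vartheta(\tau),\al).
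\end{equation*}
It is smooth in $(s,y)$ and locally Lipschitz in $\tau$. Note that $U$ does not depend on $s$.

\begin{lemma}\label{cost}
Let $N$ and $J$ be large. For $G=G_a$ and $|s|\leq2$, the integral \eqref{fl1} over $\si\geq J-1$ is finite, and the integral
\eqref{fl2} is bounded uniformly in $\si\geq J-1$, as is $\int G_a^2\,dy$. Moreover, there is $c>0$ such that
\begin{equation}\label{low}
\int_0^1\!\!\int_{\Omega_2}|\d_sG_a|^2\,dy\,ds\geq c,\qquad\si\geq J.
\end{equation}
\end{lemma}

\begin{proof}
At a fixed time, $G_a$ is supported in $\Omega_4$, and $A_0^2|\Omega_4|=O^*(\e^{12})$. We have
\begin{equation*}
|G_a|\leq CA_0,\qquad|\nabla_yG_a|^2+|\tau|^{\gamma-2}|G_a|^{p+1}\leq Cm^2A_0^2,\qquad|\tau\d_\tau G_a|\leq C2^{\si/2}\e^{-3}A_0.
\end{equation*}
Since $|\tau|m^2=\e^{-11}$ and $\rho<1/2$, the interval $j\leq\si\leq j+1$ contributes
\begin{equation*}
O^*\bigl(\e+2^j\e^6|\tau|\bigr)=O^*\bigl(\e+2^{-j}\e^{-4}\bigr)
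\end{equation*}
to \eqref{fl1}. This is summable for large $N$. Next, $\d_sG_a=\d_sw$, and \eqref{W0} shows that the integral of $|\d_sw|^2$
over $\R^d$ and any unit interval in $s$ is $2\sum b_i^2+O^*(\e)$. The remaining terms in \eqref{fl2} tend to zero.
\end{proof}

\section{Estimates for the Error}\label{er}

We shall compare $G_a$ with exact solutions that agree with it at a late time $\si=j_*>J$. Let $\tilde G$ be the product of
$G_a$ with a fixed cutoff in $s$ and a cutoff in $\si$ whose derivatives are bounded independently of $j_*$. We take these equal
to $1$ near $[0,1]$ and $[J,j_*]$, and supported in $[-1,2]$ and $[J-1,j_*+1]$, respectively. Then $\tilde u=|\tau|^{d/2}\tilde G$
is a Lipschitz function with compact support in $t>0$, and $\Box\tilde u$ is bounded. Also, $|\tilde u|\leq1$ because
$|\tilde u|^{p-1}\leq C\tau^2m^2$.

To avoid questions of regularity, let $f_*$ be the odd, globally Lipschitz function with $f_*'(u)=p\min(|u|,j_*)^{p-1}$. Let
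$\mathcal F$ be the part of the half-space $t+x_1>0$ where $s>1$ or $\si>j_*$, and let $u_*$ solve
\begin{equation}\label{us}
\Box u_*+f_*(u_*)=1_{\mathcal F}\cdot\bigl(\Box\tilde u+f(\tilde u)\bigr),\qquad u_*=0\quad\text{for large $t$.}
\end{equation}
Since $\mathcal F$ contains its causal future, we have $u_*=\tilde u$ in $\mathcal F$. Write $u_*=|\tau|^{d/2}G_*$ and
\begin{equation*}
e(\si)^2=\int_0^1\!\!\int_{\R^d}|\d_s(G_*-G_a)|^2\,dy\,ds,\qquad J\leq\si\leq j_*.
\end{equation*}
The difference $u_*-\tilde u$ solves a linear wave equation with a locally square integrable source. Its tangential derivatives
thus have $L^2$ traces on the level sets of $s$ and $\tau$, which depend continuously on the level, and the energy identities
below are justified by smoothing the source. In particular, $e$ is continuous and $e(j_*)=0$.

The point of the next result is that the error grows by an absolute factor at each conversion, and hardly at all otherwise. We
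put $\iota_j=1$ if $N$ divides $j$, and $\iota_j=0$ if not.

\begin{prop}\label{step}
There are positive absolute constants $c_1,C_1,C_2$ with the following property. Let $N$ be large, let $J$ be large depending
on $N$ and $K$, and set
\begin{equation*}
\delta_j=k_j^{C_1}\bigl(2^{-c_1j}+\e_j^{K/2}\bigr).
\end{equation*}
If $J\leq j<j_*$ and $e(j+1)+\delta_j\leq k_j^{-C_2}$, then
\begin{equation*}
\sup_{j\leq\si\leq j+1}e(\si)\leq\exp\bigl(C_1\iota_j+C_1\e_j^{1/4}\bigr)\cdot\bigl(e(j+1)+\delta_j\bigr).
\end{equation*}
\end{prop}

\begin{proof}
In the estimates below, $k$ and $\e$ stand for $k_j$ and $\e_j$, and the constants $c,C$ are absolute. Since $J$ is chosen
last, any factor $O^*(1)$ is smaller than any fixed positive power of $k$.

\Step{1} \textit{Localization and scaling.} In the region $s>0$, $\si>j$, the function $G_*$ is supported in the causal past of
the support of $\tilde G$. By Lemma \ref{inv}(b), it vanishes unless
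\begin{equation*}
\operatorname{dist}(y,\mathcal K_0)\leq2|\tau_j|^{1/2}+Cj^2\ell_j\leq k\ell_j.
\end{equation*}
Let $i$ be the largest integer with $\rho^i\geq k\ell_j$, so that $1\leq2^{j-i}\leq2k$. The portions of $\mathcal K_0$ that
descend from distinct points of $\mathcal C_i$ are at least $ci^2\rho^i$ apart. Hence $G_*$ splits into pieces with disjoint
supports, one for each point of $\mathcal C_i$. The corresponding pieces of $\tilde G$ are translates of one another. By
uniqueness for \eqref{us} in this region, so are those of $G_*$. From now on, we consider a single piece.

We introduce the variables
\begin{equation*}
T=m_j^2\tau/k_j,\qquad S=k_js,\qquad X=m_jy
\end{equation*}
and divide $G_*,G_a,U,w,A$ by the value of $A_0$ at $\si=j$, without changing their names. Then $\mathcal P(G)$ becomes
$2\d_S\d_TG-\Delta G+qf(G)$, where $q=(\tau/\tau_j)^{\gamma-2}$ is comparable to $1$. The variable $T$ ranges over an interval
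$[T_-,T_+]$ of length at most $\e^{-3}$, and $d\vartheta/dT=\omega\equiv2^{j/2}$. Both $U$ and $w$ are bounded, and the piece
lies in a ball of radius $k^2$ in $X$.

Let $z=G_*-G_a$ for $0\leq S\leq k$ and $z=0$ for $S>k$, and put $\zeta=\d_Sz$. With $\|\cdot\|$ denoting the norm of
$L^2(\{S>0\}\times\R^d)$, the ratio of $\|\zeta(T)\|$ to $e(\si)$ is a constant between $k^{-C}$ and $k^C$. For $S>0$, we have
\begin{equation}\label{z}
2\d_T\zeta-\Delta z+q\bigl[f(G_a+z)-f(G_a)\bigr]+1_{S<k}\,\mathcal E=0,\qquad\mathcal E=\mathcal P(G_a).
\end{equation}
In the rest of this proof, $f$ denotes the rescaled truncation $f_*$. It is independent of $S$, it agrees with the power on the
ranges of $U$ and $G_a$, and all the pointwise inequalities below hold uniformly in the level of truncation.

Let $\Phi=\int_0^z[f(U+r)-f(U)]\,dr$. Since $|U+rz|\geq|U|/2$ on at least a third of the interval $0\leq r\leq1$, we have
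\begin{equation}\label{Phi}
\Phi=z^2\int_0^1(1-r)f'(U+rz)\,dr\geq cf'(U)z^2.
\end{equation}
Given $T_1\in[T_-,T_+]$, let $M^2=M(T_1)^2$ be the supremum of
\begin{equation}\label{M}
\int_{S_0}^\infty\!\!\int\zeta^2\big|_{T=T_0}\,dX\,dS+\int_{T_0}^{T_+}\!\!\int\Bigl(\frac12|\nabla z|^2+q\Phi\Bigr)\Big|_{S=S_0}\,dX\,dT
\end{equation}
over $T_1\leq T_0\leq T_+$ and $S_0\geq0$. This is continuous in $T_1$, and $M(T_+)=\|\zeta(T_+)\|$. We make the bootstrap
assumption $M\leq k^{-C_0}$, where $C_0$ is a large absolute constant. All norms in $T$ are taken over $[T_0,T_+]$. Since
$z=0$ for $S\geq k$,
\begin{equation}\label{crude}
\sup_{T,S}\|z\|_{L^2_X}+\|\nabla z\|_{L^2_{T,S,X}}\leq Ck^{1/2}M.
\end{equation}

\Step{2} \textit{Nonlinear remainders.} Set
\begin{equation*}
\cN_0=f(U+z)-f(U)-f'(U)z,\qquad\cN_1=f(G_a+z)-f(G_a)-f'(G_a)z.
\end{equation*}
Let $r_1=\min(p,1+1/n)$ and $r_2=\max(r_1,p-1)$. Treating $|z|\leq1$ and $|z|\geq1$ separately, one finds that
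\begin{equation*}
|\cN_1-\cN_0|\leq C\bigl(|z|^{r_1}+|z|^{r_2}\bigr),\qquad|\cN_1|\leq C\bigl(|z|^{r_1}+|z|^p\bigr).
\end{equation*}
For $1\leq r\leq r_2$, our assumption \eqref{range} gives $(n-2)r<n$ and $d(r-1)/2<2$. The Gagliardo--Nirenberg inequality on
the half-space, optimized under dilations in $S$, reads
\begin{equation*}
\bigl\||z|^r\bigr\|\leq C\|z\|^{r-n(r-1)/2}\,\|\zeta\|^{(r-1)/2}\,\|\nabla z\|^{d(r-1)/2}.
\end{equation*}
By \eqref{crude}, the norm of $|z|^r$ in $L^1_TL^2_{S,X}$ is thus at most $k^CM^r$. The norm of $|z|^p$ in
$L^1_TL^2_SH^{-2}_X$ is at most $k^CM^p$. Indeed, if $p\leq2$, this follows from \eqref{crude} and the embedding
$L^{2/p}\subset H^{-2}$, which holds since $\gamma<2$. If $p>2$, then $d\leq3$ and $L^1\subset H^{-2}$, and we write
$|z|^p=|z|\cdot|z|^{p-1}$. For large $C_0$, we conclude that
\begin{equation}\label{non}
\|\cN_1-\cN_0\|_{L^1_TL^2_{S,X}}+\|\cN_1\|_{L^1_TL^2_SH^{-2}_X}\leq k^{-1}M.
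\end{equation}
Going back to \eqref{z}, we also obtain
\begin{equation}\label{dT}
\|\d_T\zeta\|_{L^1_TL^2_SH^{-2}_X}+\sup_S\|\d_Tz\|_{L^1_TH^{-2}_X}\leq k^C.
\end{equation}

\Step{3} \textit{Averaging.} Call a function \textit{oscillatory} if it has the form $b(\vartheta(T),T,S,X)$, where $b$ has
period $1$ and mean zero in its first argument, is bounded by $k^C$, and is H\"older continuous in $(T,S)$ with exponent
$\min(1,p-1)$ and constant $k^C$. Define
\begin{equation*}
V=qA^{p-1},\qquad B=V\cdot\bigl(\d_xg(w/A,\al)-1\bigr),
\end{equation*}
with $B=0$ outside $\Omega_2$. By Lemma \ref{prof}, the functions
\begin{equation*}
qf'(U)-V,\qquad qf'(G_a)-V-B
\end{equation*}
are oscillatory. Since $\d_SU=0$ and $h$ has mean zero, Proposition \ref{wkb} shows that $\mathcal E$ is an oscillatory
function plus $O^*(\e^K)$.

Divide $[T_0,T_+]$ into intervals of length $1/\omega$ and at most one shorter interval, and let $\mathbb E$ denote averaging
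in $T$ over each of them. Call a function $\varphi$ of $T$ with values in $L^2_X$ or $L^2_{S,X}$ \textit{slow} if
\begin{equation*}
\|\varphi\|_{L^\infty_TL^2}\leq k^C,\qquad\|\varphi-\mathbb E\varphi\|_{L^2_TL^2}\leq k^C\omega^{-1/6}.
\end{equation*}
The second bound follows from the first whenever $\|\d_T\varphi\|_{L^1_TL^2}\leq k^C$. Moreover, $z$ is slow for each fixed
$S$. Indeed, $z-\mathbb Ez$ has norm at most $k^C\omega^{-1/2}$ in $L^2_TH^{-2}_X$ by \eqref{dT}, it has norm at most $k^C$ in
$L^2_TH^1_X$ by \eqref{M} and \eqref{crude}, and we may interpolate.

If $b$ is oscillatory, then $|\mathbb Eb|\leq k^C\omega^{-c}$ outside the shorter interval. Replacing $\varphi_i$ by
$\mathbb E\varphi_i$, we deduce that
\begin{equation}\label{osc}
\Bigl|\int b\,\varphi_1\varphi_2\Bigr|\leq k^C\omega^{-c}\qquad\text{if $\varphi_1,\varphi_2$ are slow.}
\end{equation}
The same bound, with a smaller $c$, holds for the integrals of $b\zeta$ and $bz\zeta$ over
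\begin{equation*}
\mathcal Q=[T_0,T_+]\times[S_0,\infty)\times\R^d.
\end{equation*}
To see this, mollify $b$ in $S$ at the scale $\omega^{-c/2}$, which costs a negative power of $\omega$ by H\"older continuity.
Then integrate by parts in $S$ and apply \eqref{osc} at each fixed $S$, with $\varphi_1=z$ and with $\varphi_2$ equal to $z$ or
to the characteristic function of the ball from Step 1.

From now on, let $\delta^2=k^C(\omega^{-c}+\e^K)$, where $C$ may increase and $c$ may decrease finitely many times. We call a
quantity \textit{negligible} if it is bounded by $\e^{1/3}M^2+\delta^2$ times a constant depending on $N$ and $K$. Since $V$ is
comparable to $1$ on $\Omega_3$, it follows from \eqref{Phi} and \eqref{osc} that
\begin{equation}\label{mass}
\sup_S\int_{T_0}^{T_+}\!\!\int_{\Omega_3}z^2\,dX\,dT\leq CM^2+\delta^2.
\end{equation}
Recall that $k=\e^{-8}$. If $\sup_T\|\varphi\|\leq CM$, then \eqref{mass} gives
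\begin{equation}\label{six}
\e^6\int_{\mathcal Q\cap\Omega_3}|z\varphi|\leq C\e^6k^{1/2}\e^{-3/2}(M+\delta)M=C\e^{1/2}(M+\delta)M,
\end{equation}
which is negligible.

\Step{4} \textit{The energy identity.} The bracket in \eqref{z} may be written as
\begin{equation*}
\bigl[f(U+z)-f(U)\bigr]+\bigl[f'(G_a)-f'(U)\bigr]z+\cN_1-\cN_0.
\end{equation*}
As $U$ does not depend on $S$, the product of the first term with $\zeta$ is $\d_S\Phi$. We multiply \eqref{z} by $\zeta$,
integrate over $\mathcal Q$, and use Steps 2 and 3. This shows that \eqref{M} is at most
\begin{equation}\label{en}
\|\zeta(T_+)\|^2+\int_{\mathcal Q}Bz\zeta+\text{negligible terms}.
\end{equation}

\Step{5} \textit{The normal form.} We claim that
\begin{equation}\label{nf}
\Bigl|\int_{\mathcal Q}Bz\zeta\Bigr|\leq C\iota_j\,\e^3\int_{T_0}^{T_+}\|\zeta\|^2\,dT+\text{negligible terms}.
\end{equation}
By Taylor's formula, $B$ is the sum of $2(m/m_j)^2\al\e^2W^0$, a wave sum of order $4$, and a remainder bounded by $\e^6$. In
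particular, $|B|\leq C\e^3$. The remainder is handled by \eqref{six}. The harmonics that do not depend on $S$ contribute only
boundary terms at $S=S_0$, and these are negligible by \eqref{mass}.

Every other real harmonic $B'$ is supported in $\Omega_2$ and changes sign under a shift $S\mapsto S+\Sigma$. Let $\mathfrak b$
be a bound for $B'$, $\d_TB'$ and the $X$-derivatives of $B'$ up to second order. For the harmonics of the leading term, we
have $\Sigma\leq C$ and $\mathfrak b\leq C\iota_j\e^3$, and their number is absolute. For the others, $\Sigma=O^*(1)$ and
$\mathfrak b=O^*(\e^4)$. It is therefore enough to prove \eqref{nf} for $B'$, with $C(\Sigma)\mathfrak b$ in place of
$C\iota_j\e^3$ and $C(\Sigma)$ growing polynomially.

Let $\tilde V=(m/m_j)^2(1+\e Q\chi_3)$, with $\e$ evaluated at $\si$. This is comparable to $1$ everywhere, has a bounded
$T$-derivative, and equals $V$ on $\Omega_3$. The operator $\cH=\tilde V-\Delta$ is independent of $S$. Its inverse is bounded
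from $L^2$ to $H^2$ and from $H^{-2}$ to $L^2$. By the maximum principle, the kernel of $\cH^{-1}$ is dominated by that of
$(c-\Delta)^{-1}$. We rewrite \eqref{z} as
\begin{equation*}
2\d_T\zeta=-\cH z+\mathcal G,\qquad\mathcal G=(\tilde V-V)z-Bz-bz-q\cN_1-1_{S<k}\,\mathcal E,
\end{equation*}
where $b$ is oscillatory. Write $\varphi^+(S)=\varphi(S+\Sigma)$, let $(\cdot,\cdot)$ be the pairing in $X$, and set
\begin{equation*}
Z(T)=\int_{S_0}^\infty\bigl(B'\zeta,\,\cH^{-1}(\zeta+\zeta^+)\bigr)\,dS.
\end{equation*}
Then $|Z|\leq C\mathfrak bM^2$ is negligible. With $\varphi_1=B'\cH^{-1}(\zeta+\zeta^+)$ and $\varphi_2=\cH^{-1}B'\zeta$, we
have
\begin{align}\label{Z}
2Z'&=-\int_{S_0}^\infty(z+z^+,B'\zeta)\,dS-\int_{S_0}^\infty(z,\cH\varphi_1)\,dS\notag\\
&\quad+\int_{S_0}^\infty\bigl[(\mathcal G,\varphi_1)+(\mathcal G+\mathcal G^+,\varphi_2)\bigr]\,dS+O(\mathfrak b\|\zeta\|^2).
\end{align}
Since $\|z^+-z\|\leq\Sigma\|\zeta\|$, the first integral equals $2\iint B'z\zeta+O(\Sigma\mathfrak b\|\zeta\|^2)$. This is the
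term we wish to estimate.

For the second integral, let $\Lambda=\cH B'\cH^{-1}\zeta$. This function is supported in $\Omega_2$ and satisfies
$\|\Lambda\|\leq C\mathfrak b\|\zeta\|$. Because $B'$ changes sign under the shift, $\cH\varphi_1=\Lambda-\Lambda^+$, whence
\begin{equation*}
\int_{S_0}^\infty(z,\cH\varphi_1)\,dS=\int_{S_0}^{S_0+\Sigma}(z,\Lambda)\,dS+\int_{S_0}^\infty(z^+-z,\Lambda^+)\,dS.
\end{equation*}
The last term is $O(\Sigma\mathfrak b\|\zeta\|^2)$. By \eqref{mass}, the time integral of the other one is at most
$C\Sigma^{1/2}\mathfrak b\,\e^{-3/2}(M+\delta)M$, which is negligible.

Finally, the terms that involve $\mathcal G$ are negligible after integration in $T$. Note that $\varphi_1,\varphi_2$ are
bounded by $C\e^3M$ in $L^\infty_TL^2_SH^2_X$, and that they are slow by \eqref{dT}. We may thus treat $Bz$ by \eqref{six},
$\cN_1$ by \eqref{non}, and $bz$ and $\mathcal E$ by Step 3. As for $(\tilde V-V)z$, its support is at distance at least
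$c\e^{-1/2}$ from $\Omega_2$ in the variable $X$. The decay of the kernel of $\cH^{-1}$ and \eqref{crude} then bound its
contribution by $k^C\exp(-c\e^{-1/2})M^2$. Integrating \eqref{Z}, we obtain \eqref{nf}.

\Step{6} \textit{Conclusion.} Taking the supremum in \eqref{en} and using \eqref{nf}, we get
\begin{equation*}
(1-\e^{1/4})\,M(T_1)^2\leq\|\zeta(T_+)\|^2+\delta^2+C\iota_j\,\e^3\int_{T_1}^{T_+}M(T)^2\,dT.
\end{equation*}
Since $T_+-T_-\leq\e^{-3}$, Gronwall's inequality yields
\begin{equation*}
M(T_1)\leq\exp\bigl(C\iota_j+C\e^{1/4}\bigr)\cdot\bigl(\|\zeta(T_+)\|+\delta\bigr).
\end{equation*}
We choose $c_1$ and $C_1$ so that this becomes the asserted estimate when expressed in terms of $e(\si)$. If $C_2$ is large
enough, the right hand side is at most $k^{-C_0}/2$. By continuity, the bootstrap assumption then holds down to $T_1=T_-$.
\end{proof}

\begin{corollary}\label{stab}
One can choose $N$, $K$, $J$ so that $e(\si)\leq1/k$ for all $j_*>J$ and $J\leq\si\leq j_*$.
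\end{corollary}

\begin{proof}
The interval $[j,l]$ contains at most $1+2\log_\la(k_l/k_j)$ multiples of $N$. Hence there is an absolute constant
$C_3\geq C_2+1$ such that
\begin{equation*}
\prod_{i=j}^l\exp\bigl(C_1\iota_i+C_1\e_i^{1/4}\bigr)\leq C(k_l/k_j)^{C_3},\qquad J\leq j\leq l,
\end{equation*}
once $J$ is so large that $\sum_{i\geq J}\e_i^{1/4}\leq1$. As $C_3$ does not depend on $N$ or $K$, we may now fix these two
integers so that $\delta_j\leq2k_j^{-2C_3}$. Starting from $e(j_*)=0$, downward induction gives
\begin{equation*}
\sup_{j\leq\si\leq j+1}e(\si)\leq C\sum_{l\geq j}(k_l/k_j)^{C_3}\,k_l^{-2C_3}\leq C(N)\,k_j^{-2C_3}.
\end{equation*}
For large $J$, this bound supplies the hypothesis of Proposition \ref{step} at the next step, and it implies the corollary.
\end{proof}

\section{The Non-Scattering Solutions}\label{ns}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $N$, $K$, $J$ as in Corollary \ref{stab}.

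\Step{1} We first pass to the limit $j_*\to\infty$. The energy identity for \eqref{us} shows that the energy of $u_*$ at $t=0$,
computed with the primitive of $f_*$, equals
\begin{equation*}
-\iint_{\mathcal F}\bigl(\Box\tilde u+f(\tilde u)\bigr)\,\d_t\tilde u\:dx\,dt.
\end{equation*}
By the divergence theorem, this is the flux of $\tilde u$ through the boundary of $\mathcal F$. It is bounded independently of
$j_*$ by Lemmas \ref{inv}(c) and \ref{cost}.

Let $u^*$ be the solution of $\Box u^*+f_*(u^*)=0$ that has the same data as $u_*$ at $t=0$. By finite speed of propagation,
$u^*=u_*$ outside $\mathcal F$. By conservation of energy, the functions $u^*$ are bounded in $H^1_{\mathrm{loc}}(\R^{1+n})$.
Along a subsequence, they converge to some $u$ weakly in this space and almost everywhere. Since $p<2(n+1)/(n-1)$, they also
converge strongly in $L^p_{\mathrm{loc}}$, so $f_*(u^*)\to f(u)$ in $L^1_{\mathrm{loc}}$. By lower semicontinuity and Fatou's
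lemma, $(u,\d_tu)$ is bounded in $\mathcal X$. Thus $u$ is a finite-energy solution of \eqref{we}.

\Step{2} Write $u=|\tau|^{d/2}G$ and let $\mathcal Z_j$ be the part of $\Omega_2$ where $0<s<1$ and $j<\si<j+1$. Note that
$\d_s=(\d_t-\d_{x_1})/2$. Using \eqref{low}, Corollary \ref{stab} and the weak lower semicontinuity of the norm of
$\d_s(G_*-G_a)$, we find that
\begin{equation}\label{fin}
\iint_{\mathcal Z_j}|\nabla_{t,x}u|^2\,dx\,dt\geq\iiint_{\mathcal Z_j}|\d_sG|^2\,\frac{dy\,ds\,d\tau}{\tau^2}\geq\frac c{|\tau_j|}
\end{equation}
for all large $j$. Let $\mathcal K$ be the image of $\mathcal K_0$ under the stereographic map
\begin{equation*}
y\mapsto\frac{(1-|y|^2/4,\;y)}{1+|y|^2/4}\:.
\end{equation*}
This is a compact subset of $S^{n-1}$ of measure zero. By \eqref{tx}, on $\mathcal Z_j$ the time $t$ is comparable to
$1/|\tau_j|$, one has $0\leq t-|x|\leq s\leq1$, and
\begin{equation*}
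\operatorname{dist}(x/|x|,\mathcal K)\leq Cj^2\ell_j+Ct^{-1}=Cj^2\e_j^5|\tau_j|^{1/2}+Ct^{-1}\leq t^{-1/2}.
\end{equation*}
In other words, $x\in\Gamma(t)$ on $\mathcal Z_j$. Part (a) now follows from \eqref{fin}.

\Step{3} Since $\mathcal K$ is compact and has measure zero, $|\Gamma(t)|=o(t^{n-1})$. A free wave with smooth, compactly
supported data satisfies $|\nabla_{t,x}u_L|\leq Ct^{-(n-1)/2}$, so its energy in $\Gamma(t)$ tends to zero. By density and
conservation of energy, the same is true for every finite-energy free wave. Hence part (b) follows from part (a).
\end{proof}

\begin{corollary}\label{dense}
Under the assumptions of Theorem \ref{main}, the data for which the solution of \eqref{we} does not scatter form a dense subset
of $\mathcal X$. Their energies take all values in $(0,\infty)$.
\end{corollary}

\begin{proof}
Let $u$ be the solution constructed above. For $\Lambda>0$, the function
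\begin{equation*}
u_\Lambda(t,x)=\Lambda^{-2/(p-1)}\,u(t/\Lambda,x/\Lambda)
\end{equation*}
is again a solution, and it satisfies part (b) of the theorem with $\Lambda\Gamma(t/\Lambda)$ in place of $\Gamma(t)$. Its energy
is $\Lambda^{n-2-4/(p-1)}$ times that of $u$. The exponent is negative, which proves the second assertion and shows that the data
of $u_\Lambda$ tend to zero in $\mathcal X$ as $\Lambda\to\infty$.

Now let $(\varphi_0,\varphi_1)$ be smooth data with compact support. Since $\mathcal K_0$ lies in the unit ball, every point of
$\mathcal K$ has first coordinate at least $3/5$. Translate $(\varphi_0,\varphi_1)$ far in the negative $x_1$-direction. For $x^0$
in the translated support, $x\in\Lambda\Gamma(t/\Lambda)$ and large $t$, we then have
\begin{equation*}
|x-x^0|\geq|x|-x^0\cdot x/|x|>t+1.
\end{equation*}
By finite speed of propagation, adding the translated data to those of $u_\Lambda$ does not change the solution near
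$\Lambda\Gamma(t/\Lambda)$ for large $t$. The resulting solution therefore does not scatter. Translating back, we obtain
non-scattering data that converge to $(\varphi_0,\varphi_1)$ as $\Lambda\to\infty$. Since smooth data with compact support are
dense in $\mathcal X$, the proof is complete.
\end{proof}

\end{document}
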